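\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\pp}{\mathbf{p}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\cc}{\mathrm{c.c.}}
\newcommand{\Zapp}{Z_{\mathrm{app}}}
\newcommand{\Div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
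\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{Validity of the Nonlinear Schr\"odinger Approximation for Two-Dimensional Water Waves on Shear Currents with Non-Constant Vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study small wave packets on a shear current for the two-dimensional Euler equations with a free surface, gravity and finite depth. The Nonlinear Schr\"odinger equation for their envelopes was derived formally by Johnson in 1976, but error estimates have been available only for irrotational flows. We prove that the approximation is valid on every monotone current with a strictly concave or linear profile, however strong. The result covers all downstream carrier waves and a class of upstream ones. Wave packets of height $\eps$ exist and follow the approximation up to time $\tau_0/\eps^2$ for any $\tau_0>0$. The vorticity creates a continuum of resonances, which obstructs the usual normal-form transform. We control them by showing that the resonant waves leave the packet before they can grow by more than a bounded factor.
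\end{abstract}

\section{Introduction}

We consider an incompressible, inviscid fluid which occupies the region $-1<z<\eta(x,t)$, $x\in\R$, and moves under gravity. Depth and gravity are scaled to one. The velocity $V=(u,v)$ and the pressure $P$ satisfy
\begin{align}
V_t+(V\cdot\nabla)V=-\nabla P-(0,1),\qquad \nabla\cdot V&=0 &&\text{for } -1<z<\eta, \label{euler}\\
\eta_t+u\eta_x=v,\qquad P&=0 &&\text{at } z=\eta,\\
v&=0 &&\text{at } z=-1. \label{bot}
\end{align}
The flow is not assumed to be irrotational. Every shear current $V=(U(z),0)$, $\eta=0$, is a solution. After a Galilean transformation we have $U(0)=0$. Throughout the paper we assume that $U\in C^\infty([-1,0])$ satisfies
\begin{equation}\label{U}
U(0)=0,\qquad U'(0)\ge0,\qquad\text{and either } U''<0 \text{ in } (-1,0) \text{ or } U''\equiv0 .
\end{equation}
Examples are the parabolic profile $U=-\lambda z^2$, $\lambda>0$, of open channel flow, logarithmic profiles, and currents of constant vorticity. Decreasing convex profiles are obtained by reflection. The range of $U$ is $I=[U(-1),0]$.

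A linear wave with wave number $k$ and phase velocity $c\notin I$ corresponds to a non-trivial solution of Rayleigh's problem
\begin{equation}\label{ray}
\big((c-U)^2\xi'\big)'=k^2(c-U)^2\xi,\qquad \xi(-1)=0,\qquad c^2\xi'(0)=\xi(0).
\end{equation}
There are two even branches; see \cite{LZ} or Lemma \ref{spec}. The \emph{downstream} branch $c_+(k)>0$ exists for all $k$. The \emph{upstream} branch $c_-(k)<U(-1)$ exists for $|k|<k_*$, where $0<k_*\le\infty$. We fix one branch $c=c_\sigma$, $\sigma=\pm1$, and a wave number $k_0>0$ on it, and we put
\[
\omega(k)=kc(k),\qquad \omega_0=\omega(k_0),\qquad c_0=c(k_0),\qquad c_g=\omega'(k_0).
\]
With
\[
\EE=e^{i(k_0x-\omega_0t)},\qquad X=\eps(x-c_gt),\qquad \tau=\eps^2t,\qquad 0<\eps\ll1,
\]
the ansatz $\eta=\eps A(X,\tau)\EE+\cc+\OO(\eps^2)$ leads formally to the Nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{NLS}
A_\tau=\tfrac{i}{2}\,\omega''(k_0)A_{XX}+i\nu|A|^2A,\qquad \nu\in\R .
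\end{equation}
For $U=0$ this goes back to Zakharov \cite{Za68}. For general currents it is due to Johnson \cite{J76} and to Oikawa, Chow and Benney \cite{OCB}. The current is not a minor correction. Already constant vorticity can change the sign of $\nu$ and suppress the Benjamin--Feir instability \cite{TKM,CN}.

A formal derivation does not show that \eqref{NLS} predicts the motion of the water. Three-wave resonances can make the approximation fail \cite{S05,SSZ}. The reason is that the error equation contains linear terms of size $\eps$, which have to be controlled for a time of order $\eps^{-2}$.

For irrotational flows these terms can be removed by a normal-form transform or a modified energy. In this way the NLS approximation was justified in infinite depth by Totz and Wu \cite{TW}, by Totz \cite{T} in three dimensions, and by Ifrim and Tataru \cite{IT}. Finite depth was treated by D\"ull, Schneider and Wayne \cite{DSW}. D\"ull \cite{D} included surface tension and admitted finitely many additional resonances, provided they are stable.

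With vorticity much less is known. Solutions of size $\eps$ exist for times of order $\eps^{-2}$ if the vorticity is constant and the depth infinite \cite{ITv}, in which case the problem still reduces to equations on the surface. Long lifespans are also known in three dimensions if the vorticity is small \cite{GP}. We are not aware of a justification of \eqref{NLS} on a current with $U''\not\equiv0$, or of a proof that wave packets on such a current exist for the required time.

There are three obstacles. First, the linearization at the current has the continuous spectrum $kI$ of frequencies at every wave number $k$. The resonance condition
\[
(k+k_0)U(z')-kU(z)=\omega_0
\]
can be solved for all large $k$, so the resonant wave numbers fill half-lines. Second, the shear makes Sobolev norms grow already in the linear theory, so there is no conserved high-order energy which could be modified. Third, the problem is quasilinear and does not reduce to the surface.

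For downstream waves we need no assumption on $k_0$. For upstream waves we assume that there is a $k_1\in[k_0,k_*)$ with
\begin{equation}\label{up}
\omega'<U(-1)\ \text{ on } [0,k_1],\qquad \omega'>c_g\ \text{ on } (k_1,k_*).
\end{equation}
This holds for all sufficiently small $k_0$. If $\omega$ is strictly convex on $(0,k_*)$, it only says that $c_g<U(-1)$.

\begin{theorem}\label{main}
Let $U$ satisfy \eqref{U}. Let $k_0>0$ be any wave number on the downstream branch, or a wave number on the upstream branch which satisfies \eqref{up}. Let $\nu$ be given by \eqref{nu}. Then for all $\tau_0>0$, all $s\in\N$ and every solution $A\in C^0([0,\tau_0],\mathcal S(\R))$ of \eqref{NLS} there are $\eps_0,C>0$ with the following property. For all $\eps\in(0,\eps_0)$ the problem \eqref{euler}--\eqref{bot} has a classical solution on $[0,\tau_0/\eps^2]$ which tends to the current as $|x|\to\infty$ and for which
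\[
\mathrm{Err}=\big(\eta,\,u|_{z=\eta},\,v|_{z=\eta}\big)-\Big(\eps A(X,\tau)\,\EE\,\big(1,\,c_0^{-1},\,-i\omega_0\big)+\cc\Big)
\]
satisfies
\[
\sup_{0\le t\le\tau_0/\eps^2}\|\mathrm{Err}\|_{H^s(\R)}\le C\eps^{3/2},\qquad
\sup_{0\le t\le\tau_0/\eps^2}\|\mathrm{Err}\|_{W^{s,\infty}(\R)}\le C\eps^{2}.
\]
\end{theorem}

If no rate is asked for, the envelope only needs to have finite energy.

\begin{corollary}\label{cor}
Let $U$, $k_0$, $\nu$ be as above, and let $A\in C^0([0,\tau_0],H^1(\R))$ solve \eqref{NLS}. Then for small $\eps$ there are solutions of \eqref{euler}--\eqref{bot} on $[0,\tau_0/\eps^2]$ which tend to the current as $|x|\to\infty$ and satisfy $\sup_{x,t}|\eta-(\eps A\EE+\cc)|=o(\eps)$.
\end{corollary}

Neither $U$ nor $A$ nor $\tau_0$ has to be small, and no analyticity is required. Theorem \ref{thm2} gives more. It describes the whole flow up to an error $\eps^N$ for any $N$. It also shows that the description is stable under perturbations of the initial data which rearrange the vorticity and are of the size of a sufficiently high power of $\eps$.

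An assumption of the type \eqref{U} is to be expected for such a result. Liu and Zeng \cite{LZ} proved that a strictly monotone current is spectrally stable if $U'U''\le0$. They also proved that it is unstable if it has a non-degenerate interior inflection value or if $\{U'U''>0\}$ accumulates at the bottom or at the surface; see also \cite{HL}. We do not treat surface tension, concave profiles whose curvature vanishes at some but not all interior points, or upstream waves which violate \eqref{up}.

We now describe the proof and the plan of the paper. In Section \ref{sec2} we use the material layers of the current as coordinates, as in \cite{Za80}. The problem becomes a conservation law. With Alinhac's good unknown \cite{A89}, its linearization at an arbitrary small state is symmetric with respect to an energy of Arnold's type \cite{Ar}. In Section \ref{sec3} we construct approximate solutions of any order.

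Section \ref{sec4} contains the error estimates. A wave whose group velocity differs from $c_g$ crosses the packet in a time of order $1/\eps$, so it should be amplified only by a bounded factor. This picture is familiar from the physics of three-wave interactions \cite{KRB}. To make it rigorous we split the error into two parts. The first consists of waves on the branch of the carrier with bounded wave numbers. They resonate only through the long waves, and we can correct them explicitly. All the remaining waves, including the continuous spectrum, are overtaken by the packet. We express this by an inequality of Mourre's type \cite{M} and exploit it with a bounded monotone weight, in the spirit of \cite{K,A01}. The resulting dissipation absorbs all terms of order $\eps$, resonant or not. We obtain linear estimates which lose powers of $\eps$ and a fixed number of derivatives. As in \cite{AL,TZ}, a Nash--Moser iteration which starts from an accurate approximation overcomes both losses.

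\medskip
{\bf Notation.} We write $D=-i\partial_x$, $D_X=-i\partial_X$, $\langle X\rangle=(1+X^2)^{1/2}$ and $\gamma=U'(0)$. The constants in $\lesssim$ and $\OO$ are independent of $\eps$ and $t$, and $\eps$ is always sufficiently small. Linear equations are complexified when convenient.

\section{The water wave problem in the semi-Lagrangian formulation}\label{sec2}

Let $\Sigma=\R\times(-1,0)$. The layer which has height $y$ in the undisturbed current is displaced to $z=y+h(x,y,t)$, where $h|_{y=-1}=0$ and $h|_{y=0}=\eta$. It keeps its vorticity $u_z-v_x=U'(y)$. From now on all functions are regarded as functions of $(x,y)\in\Sigma$ and $t$. The unknown is
\[
Z=(h,q),\qquad q=(u+v\eta_x)|_{y=0}.
\]
It determines the stream function $\phi$ and the velocity by
\begin{gather}
\Div(\cA\nabla\phi)=(1+h_y)U',\qquad \phi|_{y=-1}=0,\qquad (\cA\nabla\phi)_2|_{y=0}=q, \label{ell}\\
\cA=\begin{pmatrix}1+h_y&-h_x\\-h_x&\frac{1+h_x^2}{1+h_y}\end{pmatrix},\qquad u=\frac{\phi_y}{1+h_y},\qquad v=uh_x-\phi_x. \nonumber
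\end{gather}
For $Z=0$ we have $\phi=\phi^0:=\int_{-1}^yU$. The evolution equation is
\begin{equation}\label{Z}
\Phi(Z):=Z_t+\partial_xF(Z)=0,\qquad F(Z)=\Big(\phi-\phi^0,\ \big(h+uq-\tfrac12(u^2+v^2)\big)\big|_{y=0}\Big).
\end{equation}

A small and sufficiently smooth solution of \eqref{Z} solves \eqref{euler}--\eqref{bot}. Indeed, the first component says that $h_t+uh_x=v$, so the layers are material and the vorticity is transported. Hence $V_t+(V\cdot\nabla)V+(0,1)$ is a gradient $-\nabla P$. The second component can be rewritten as
\[
(\partial_t+u\partial_x)u+\eta_x\big((\partial_t+u\partial_x)v+1\big)=0\qquad\text{at } y=0,
\]
which says that $P$ is constant along the surface.

For integers $s\ge4$ let
\[
\cX^s=\{(h,q)\in H^s(\Sigma)\times H^{s-3/2}(\R):\ h|_{y=-1}=0\},
\]
with norm $\|\cdot\|_s$, and let $\cX^\infty=\bigcap_s\cX^s$. By elliptic regularity for \eqref{ell}, $F$ is an analytic map from a neighborhood of $0$ in $\cX^s$ to $\cX^s$, and $F(0)=0$. For small $\|Z\|_4$, Moser's product estimates give
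\begin{equation}\label{tameF}
\|F(Z)\|_s\lesssim\|Z\|_s,\qquad \|DF(Z)R\|_s\lesssim\|R\|_s+\|Z\|_s\|R\|_4,
\end{equation}
and the analogous bound for $D^2F$. The same statements hold for $\tilde u:=u-U$ and $v$, with values in $H^{s-1}(\Sigma)$.

Next we symmetrize the linearized equation. Let
\[
\cV=\{\psi\in H^1(\Sigma):\psi|_{y=-1}=0\},\qquad \cH=\cV^*\times L^2(\Sigma)\times L^2(\R).
\]
We write $\psi_0=\psi|_{y=0}$, and $\delta_0$ for the Dirac measure at $y=0$. As a map from $L^2$ to $\cV^*$, $\Div$ means minus the adjoint of $\nabla$. Let $\cD=-\Div\cA\nabla:\cV\to\cV^*$ and $G=\cD^{-1}$. By \eqref{U}, the function $\varkappa=\sqrt{UU''}$ is real. With $a=1+(v_t+uv_x)|_{y=0}$ we define $Q:\cH\to\cH^*$ and $\cK:\cH^*\to\cH$ by
\[
Q=\operatorname{diag}(G,1,a),\qquad
\cK(\psi,\zeta,\alpha)=\big(U''\psi+\varkappa\zeta+(\alpha-\gamma\psi_0)\delta_0,\ \ \varkappa\psi+U\zeta,\ \ \psi_0\big).
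\]
Both are bounded and symmetric. The operator $\cK$ commutes with $\partial_x$ and with functions of $x$. We put
\[
\cP=\tilde u+\cK Q,\qquad \cL=\partial_t+\partial_x\cP .
\]

\begin{lemma}\label{lin}
Let $Z(t)$ be smooth and small, but not necessarily a solution of \eqref{Z}. For $R=(\xi,\rho)$ let
\[
\cJ R=\big(U''\xi+p\,\delta_0,\ \varkappa\xi,\ \xi_0\big),\qquad p=\rho-(v\xi_0)_x-\gamma\xi_0,\qquad \psi=G(U''\xi+p\,\delta_0).
\]
Then $D\Phi(Z)R=f=(f_1,f_2)$ is equivalent to
\begin{align}
\xi_t+\partial_x(u\xi+\psi)&=f_1 &&\text{in }\Sigma,\label{xi}\\
p_t+\partial_x(up+a\xi_0-\gamma\psi_0)&=f_2-(vf_1)_x-\gamma f_1 &&\text{at } y=0.\label{p}
\end{align}
These equations imply $\cL\cJ R=\cJ f$.
\end{lemma}

{\bf Proof.}
Let a dot denote the variation in the direction $R$ at fixed $(x,y)$. The variation of the stream function at fixed $(x,z)$ is $\hat\psi=\dot\phi-u\xi$, and that of the vorticity is $-U''\xi/(1+h_y)$. Hence $-\Div(\cA\nabla\hat\psi)=U''\xi$ in $\Sigma$. Since the vorticity on the surface is $\gamma$, we have there $u_z+\eta_xv_z=\gamma+\partial_x(v|_{y=0})$. The variation of $q$ is therefore
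\begin{equation}\label{rho}
\rho=(\cA\nabla\hat\psi)_2|_{y=0}+\gamma\xi_0+(v\xi_0)_x .
\end{equation}
Thus $\hat\psi=\psi$, and \eqref{xi} is the first component of $D\Phi(Z)R=f$.

At $y=0$ we have $q-u=v\eta_x$, $\dot v=\eta_x\dot u+u\xi_{0,x}-\dot\phi_x$ and $\dot\phi_x=f_1-\xi_{0,t}$. So the second component of $F$ has the variation
\[
\xi_0+u\rho+v(\eta_x\dot u-\dot v)=\xi_0+u\rho-v(\xi_{0,t}+u\xi_{0,x})+vf_1 .
\]
For $\hat\rho=\rho-(v\xi_0)_x$ the second equation becomes $\hat\rho_t+\partial_x(u\hat\rho+a\xi_0)=f_2-(vf_1)_x$. Subtracting $\gamma$ times the trace of \eqref{xi} gives \eqref{p}. The three components of $\cL\cJ R=\cJ f$ are $U''$ times \eqref{xi} plus $\delta_0$ times \eqref{p}, $\varkappa$ times \eqref{xi}, and the trace of \eqref{xi}.
\qed
\medskip

We write the elements of $\cH$ as $r=(\mu,\zeta,\xi_0)$ and treat the three components as independent. For $Z=0$ the operators $G$, $Q$ and $\cP$ are Fourier multipliers $G^0(D)$, $Q^0(D)$ and $\cC(D)$. The symbol $\cC(k)=\cK Q^0(k)$ acts on $\fh=\mathfrak v^*\times L^2(-1,0)\times\C$, where $\mathfrak v=\{\psi\in H^1(-1,0):\psi(-1)=0\}$. It is real, even and analytic in $k$. It is self-adjoint for the scalar product $(\cdot,\cdot)_k$ with norm
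\[
|r|_k^2=\int_{-1}^0\big(|\psi'|^2+k^2|\psi|^2+|\zeta|^2\big)dy+|\xi_0|^2,\qquad\psi=G^0(k)\mu .
\]
We give $\cH$ the corresponding scalar product $(\cdot,\cdot)=\langle Q^0(D)\cdot,\cdot\rangle$ and norm $\|\cdot\|$. The operator $K(k)r=(k^2\psi,0,0)$ on $\fh$ is compact and self-adjoint. It satisfies $(Kr,r)_k=k^2\|\psi\|_{L^2}^2$, so $0\le K\le1$. Since $\partial_kG^0=-2k(G^0)^2$, the operator of group velocity is
\begin{equation}\label{Gamma}
\Gamma(k):=\partial_k\big(k\,\cC(k)\big)=\cC(k)\big(1-2K(k)\big).
\end{equation}

\begin{lemma}\label{spec}
{\bf a)} The essential spectrum of $\cC(k)$ is $I$. Outside $I$ there are a simple eigenvalue $c_+(k)>0$ and, for $|k|<k_*$, a simple eigenvalue $c_-(k)<U(-1)$, and nothing else. Both $|c_\pm|$ are strictly decreasing in $|k|$.

{\bf b)} If $\cC(k)r=\lambda r$ with $\lambda\neq0$ and $r\ne0$, then $((1-2K)r,r)_k\ge0$. The inequality is strict for $\lambda=c_+(k)$, and $(kc_+)'>0$.

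{\bf c)} As $|k|\to\infty$, both $\cC(k)$ and $\Gamma(k)$ equal $\operatorname{diag}(0,U,0)+\OO(|k|^{-1/2})$ in the operator norm of $|\cdot|_k$. In particular $(kc_+)'\to0$.
\end{lemma}

{\bf Proof.}
a) The operator $\cC(k)-\operatorname{diag}(0,U,0)$ is compact. Let $\cC r=\lambda r$ with $\lambda\ne0$, and put $W=\lambda-U$ and $\xi=\psi/W$. Where $W\ne0$, the eigenvalue equation says that
\begin{equation}\label{eig}
\zeta=\varkappa\xi,\qquad \xi_0=\xi(0),\qquad -\psi''+k^2\psi=U''\xi,\qquad \lambda\psi'(0)=\xi_0-\gamma\psi_0 .
\end{equation}
For $\lambda\notin I$ this is \eqref{ray}. It has a non-trivial solution, unique up to a factor, if and only if
\[
\min\Big\{\int_{-1}^0 W^2(\xi'^2+k^2\xi^2)\,dy:\ \xi(-1)=0,\ \xi(0)=1\Big\}=1 .
\]
The minimum increases with $|k|$. On each side of $I$ it increases strictly to $\infty$ with the distance of $\lambda$ from $I$. It tends to $0$ as $\lambda\downarrow0$, as a test function supported in $[-\lambda,0]$ shows. For $k=0$ it equals $(\int W^{-2})^{-1}$, which tends to $0$ as $\lambda\uparrow U(-1)$. This gives the two branches. For a normalized eigenvector $e$, first order perturbation theory yields
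\begin{equation}\label{FH}
(kc_\pm)'=(\Gamma e,e)_k=c_\pm\big(1-2(Ke,e)_k\big).
\end{equation}
Hence $kc_\pm'/c_\pm<0$ for $k\ne0$.

b) We may take $r$ real. If $\lambda>0$ or $U''\equiv0$, then $\psi''=(k^2+g)\psi$ with some $g\ge0$. Since $\psi(-1)=0$, this implies $\psi'^2\ge k^2\psi^2$, and so $((1-2K)r,r)_k\ge\xi_0^2$. For $\lambda=c_+$ we have $\xi_0\neq0$, and \eqref{FH} gives $(kc_+)'>0$.

Now let $U''<0$. There is no eigenvalue $\lambda=U(y_c)$ with $-1<y_c<0$. Indeed, $W\zeta=\varkappa\psi$ and $\zeta\in L^2$ force $\psi(y_c)=0$. On $(-1,y_c)$ we have $U''/W\le0$, so \eqref{eig} gives $\psi=0$ there. Since $\lambda(k^2\psi-\psi'')=U''\psi+\varkappa\zeta\in L^2$, also $\psi'(y_c)=0$. Then $|\psi''|\lesssim|\psi|/|y-y_c|$ and Gronwall's inequality give $\psi=0$, so $r=0$.

It remains to consider $\lambda\le U(-1)$. Here $\xi\in H^2$; for $\lambda=U(-1)$ this follows from \eqref{eig} and Hardy's inequality. We have
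\begin{gather*}
(W^2\xi\xi')'=W^2(\xi'^2+k^2\xi^2),\qquad (W\xi\xi')'=W(\xi'^2+k^2\xi^2)+U'\xi\xi',\\
\psi'^2+UU''\xi^2=W^2\xi'^2-2\lambda U'\xi\xi'+(UU'\xi^2)' .
\end{gather*}
We integrate these identities and use $(W\xi)(-1)=0$ and $\lambda^2\xi'(0)=\xi_0$. The result is
\[
|r|_k^2=2\int_{-1}^0\lambda W(\xi'^2+k^2\xi^2)\,dy-(UU'\xi^2)(-1).
\]
Since $\lambda W-W^2=UW\ge0$ and $UU'\le0$, this is at least $2k^2\|\psi\|_{L^2}^2$.

c) We have $\|\psi\|_{L^2}\le|k|^{-1}|r|_k$ and $|\psi_0|\le|k|^{-1/2}|r|_k$. Inserting this into $(\cC r,r)_k=\langle\cK Q^0r,Q^0r\rangle$ gives the claim for $\cC$. The claim for $\Gamma$ follows from $\operatorname{diag}(0,U,0)K=0$. Finally $0<(kc_+)'\le c_+\to0$.
\qed
\medskip

By \eqref{FH}, $(kc_-)'\ge c_-(k_1)>c_-(0)$ for $k\ge k_1>0$, while $(kc_-)'\to c_-(0)<U(-1)$ as $k\to0$. So \eqref{up} holds for small $k_0$. In both cases of Theorem \ref{main} we can now fix $k_0<k_1<k_2$ on the chosen branch such that
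\begin{equation}\label{k12}
\begin{aligned}
&\omega'(k) \text{ lies outside $I$, on the same side as } c, &&\text{for } |k|\le k_2,\\
&\sigma\big(c_g-\omega'(k)\big)>0 &&\text{for all } |k|\ge k_1 \text{ on the branch.}
\end{aligned}
\end{equation}
Moreover $0<\sigma c_g<\sigma c_0\le\sigma c(k)$ for $|k|\le k_0$.

\section{The derivation of the NLS approximation}\label{sec3}

We expand $F(Z)=\Lambda(D)Z+F_2(Z,Z)+F_3(Z,Z,Z)+\dots$ with symmetric multilinear operators $F_j$. Their symbols $F_j(\kappa_1,\dots,\kappa_j)$ are real, because $F$ commutes with $x\mapsto-x$. The symbol
\[
\Lambda(k)(\xi,\rho)=(U\xi+\psi,\ \xi_0),\qquad\psi=G^0(k)\big(U''\xi+(\rho-\gamma\xi_0)\delta_0\big),
\]
acts on $\mathfrak x^j=\{(\xi,\rho)\in H^j(-1,0)\times\C:\xi(-1)=0\}$, $j\ge1$, as a compact perturbation of $\operatorname{diag}(U,0)$. With $\cJ$ taken at $Z=0$ we have $\cJ\Lambda=\cC\cJ$. The spectrum of $\Lambda(k)$ outside $I$ therefore consists of the eigenvalues $c_\pm(k)$, and these are algebraically simple because $\cC(k)$ is self-adjoint. Let $\pp(k)$ be the eigenvector for $c(k)$ with $\xi_0=1$, multiplied by a smooth cutoff which equals $1$ near $k_0$. Let $\pp_1=\pp(k_0)$, and let $\Pi$ be the real functional with $\Pi\pp_1=1$ and $\Pi(\Lambda(k_0)-c_0)=0$.

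Let $\fA$ be the class of $\eps$-dependent functions of $(X,\tau)$ which are bounded, uniformly in $\eps$, in $C^j([0,\tau_0],H^j(\R,\mathfrak x^j))$ for all $j$. We use the same letter for scalar functions. Let $\fA_{\rm loc}$ consist of all $Y$ with $X^jY\in\fA$ for every $j$. A \emph{packet} is a real finite sum $\sum_\ell Y_\ell\EE^\ell$ with $Y_\ell\in\fA$. It is \emph{localized} if all $Y_\ell\in\fA_{\rm loc}$. Packets and their time derivatives are $\OO(\eps^{-1/2})$ in every $\cX^s$.

Each $F_j$ is composed of products, derivatives, traces and Fourier multipliers $M(D)$ whose symbols are smooth and have derivatives of polynomial growth. We have
\[
M(D)(Y\EE^\ell)=\EE^\ell M(\ell k_0+\eps D_X)Y,
\]
and Taylor's formula in $\eps$ holds for the right-hand side in $\fA$ and in $\fA_{\rm loc}$. So the $F_j$ map packets to packets, and their leading terms are given by their symbols.

By Lemma \ref{spec} and \eqref{k12}, the operators $\Lambda(\ell k_0)-c_0$ for $|\ell|\ge2$ and $\Lambda(k)-c_g$ for $|k|\le k_0$ are invertible. We define
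\begin{gather*}
\pp_2=-(\Lambda(2k_0)-c_0)^{-1}F_2(k_0,k_0)(\pp_1,\pp_1),\qquad
\pp_0=-2(\Lambda(0)-c_g)^{-1}F_2(k_0,-k_0)(\pp_1,\pp_1),\\
Z^\circ=\big(\eps\EE\,\pp(k_0+\eps D_X)A+\eps^2\EE^2A^2\pp_2+\cc\big)+\eps^2|A|^2\pp_0 .
\end{gather*}
In $\Phi(Z^\circ)$ the terms of order $\eps$ and $\eps^2$ cancel, and so does the coefficient of $\eps^3\EE^0$. Applying $\Pi$ to the coefficient of $\eps^3\EE$ gives \eqref{NLS} with the real number
\begin{equation}\label{nu}
\nu=-k_0\Pi\Big[2F_2(k_0,0)(\pp_1,\pp_0)+2F_2(-k_0,2k_0)(\pp_1,\pp_2)+3F_3(k_0,k_0,-k_0)(\pp_1,\pp_1,\pp_1)\Big].
\end{equation}

At higher orders the packet can radiate long waves, so the mean flow need not stay localized. We therefore solve its equation without expanding in $\eps$.

\begin{lemma}\label{mean}
For every real $g\in\fA$ there are real $Y,g'\in\fA$ with
\[
\eps Y_\tau+\partial_X\big(\Lambda(\eps D_X)-c_g\big)Y=\partial_X(g+\eps g'),\qquad
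A\big(Y-(\Lambda(0)-c_g)^{-1}g\big)\in\eps^{1/2}\fA .
\]
\end{lemma}

{\bf Proof.}
For $|k|\le k_0$ and $\Im\lambda\ne0$, the norm of $(\Lambda(k)-\lambda)^{-1}$ on $\mathfrak x^j$ is bounded by a constant times a power of $1+|\Im\lambda|^{-1}$. Indeed, let $(\Lambda-\lambda)(\xi,\rho)=(f_1,f_2)$. The self-adjointness of $\cC(k)$ bounds $\|\psi\|_{H^1}$ and $|\xi_0|$. Then we use $\lambda\rho=\xi_0-f_2$ and, alternately, the equations $(U-\lambda)\xi=f_1-\psi$ and $\psi''=k^2\psi-U''\xi$.

Let $\kappa$ be dual to $X$, and let $g+\eps g'$ be the Fourier truncation of $g$ to $|\eps\kappa|\le k_0$. We extend it to a function with fixed compact support in $\tau\in\R$ whose derivatives satisfy bounds of the same kind. We take its Laplace transform in $\tau$ on the line $\Re\beta=1$, and we define $Y$ by the multiplier
\[
(\Lambda(\eps\kappa)-\lambda)^{-1},\qquad\lambda=c_g+i\eps\beta/\kappa .
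\]
For a small fixed $\delta>0$, this is bounded if $|\lambda-c_g|\le\delta$. Otherwise $|\Im\lambda|=|\lambda-c_g|/|\beta|\ge\delta/|\beta|$. So the multiplier grows at most polynomially in $|\beta|$, uniformly in $\eps$ and $\kappa$. Hence $Y\in\fA$, and $Y$ solves the equation.

Let $Y'=Y-(\Lambda(0)-c_g)^{-1}g$. Then $Y'\in\fA$, and $\partial_XY'\in\eps\fA$ by the equation. By $\|f\|_{L^\infty}^2\le\|f\|_{L^2}\|f_X\|_{L^2}$, the function $Y'$ and all its derivatives are $\OO(\eps^{1/2})$ uniformly in $X$.
\qed

\begin{lemma}\label{app}
For every $N\in\N$ there are a localized packet $Z'$ and a packet $Z''$ such that
\begin{equation}\label{Zapp}
\Zapp=(\eps A\EE\,\pp_1+\cc)+\eps^2Z'+\eps^{5/2}Z''
\end{equation}
satisfies $\|\partial_t^j\Phi(\Zapp)\|_s\lesssim\eps^N$ on $[0,\tau_0/\eps^2]$ for all $s$ and $j$.
\end{lemma}

{\bf Proof.}
Functions of the form \eqref{Zapp} are $\OO(\eps^{1/2})$ in $\cX^s$, together with their time derivatives. So we may replace $F$ by its Taylor polynomial of degree $2N+3$. We say that $Z$ has accuracy $\alpha$ if
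\[
\Phi(Z)=\eps^{\alpha+1}\partial_Xg_0+\eps^\alpha\sum_{\ell\ne0}g_\ell\EE^\ell,\qquad g_\ell\in\fA,\qquad\Pi g_1\in\eps\fA .
\]
Since $\partial_\tau|A|^2=-\omega''(k_0)\partial_X\Im(\bar AA_X)$, the function $Z^\circ$ has accuracy $3$, with all $g_\ell$ and $\eps^{-1}\Pi g_1$ in $\fA_{\rm loc}$.

Suppose that $Z$ has accuracy $\alpha\ge3$, and that $Z-Z^\circ$ is the sum of $\eps^2$ times a packet with harmonics $\pm1$ and $\eps^3$ times a packet. We add to $Z$ the correction
\[
\Big(\eps^{\alpha-1}\EE\,\pp(k_0+\eps D_X)\tilde A+2\eps^\alpha\EE^2A\tilde A\,\pp_2+\cc\Big)+\eps^\alpha\sum_\ell Y_\ell\EE^\ell ,
\]
with $\tilde A\in\fA$ to be chosen. For $\ell\ne0$ we define $Y_\ell$ by $i\ell k_0(\Lambda(\ell k_0)-c_0)Y_\ell=-g_\ell$. If $|\ell|=1$, we replace $g_\ell$ here by $g_\ell-\pp_1\Pi g_\ell$ and require $\Pi Y_\ell=0$. The mean flow $Y_0$ is given by Lemma \ref{mean} with
\[
g=-g_0+2\Re(\bar A\tilde A)(\Lambda(0)-c_g)\pp_0 .
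\]
With these choices the zeroth harmonic of the new residual lies in $\eps^{\alpha+2}\partial_X\fA$, and all other harmonics lie in $\eps^{\alpha+1}\fA$.

In the coefficient of $\eps^{\alpha+1}\EE$, the function $Y_0$ occurs only in the product $AY_0$. By Lemma \ref{mean}, this product equals
\[
A\big(2\Re(\bar A\tilde A)\pp_0-(\Lambda(0)-c_g)^{-1}g_0\big)
\]
up to $\eps^{1/2}\fA$. So the terms which contain $\tilde A$ form the linearization of the expression which gave \eqref{NLS}. Applying $\Pi$ to this coefficient, we obtain, up to $\eps^{1/2}\fA$,
\[
\tilde A_\tau-\tfrac i2\omega''(k_0)\tilde A_{XX}-i\nu\big(2|A|^2\tilde A+A^2\overline{\tilde A}\big)-\tilde g,
\]
where $\tilde g\in\fA$ does not depend on $\tilde A$. We set this to zero and solve with $\tilde A|_{\tau=0}=0$. Then $\tilde A\in\fA$, and the corrected function has accuracy $\alpha+\frac12$.

In the first step $\tilde g\in\fA_{\rm loc}$. Commuting the equation with powers of $X$ shows that then $\tilde A\in\fA_{\rm loc}$. All other corrections are $\eps^{5/2}$ times packets. Finitely many steps prove the lemma.
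\qed

\section{The error estimates}\label{sec4}

\subsection{The approximation result and the structure of the error equation}

For functions on $[0,\tau_0/\eps^2]$ we put
\[
|Z|_s=\sup_t\sum_{j\le2}\|\partial_t^jZ\|_s,\qquad [f]_s=\sup_t\sum_{j\le1}\|\partial_t^jf\|_s,\qquad d=10 .
\]

\begin{theorem}\label{thm2}
Let the assumptions of Theorem \ref{main} hold, and let $s\ge4$ and $N$ be integers. Then there are $s',N'\in\N$, an approximation $\Zapp$ as in Lemma \ref{app} and $\eps_0>0$ with the following property. For all $\eps\in(0,\eps_0)$ and all $R^0\in\cX^\infty$ with $\|R^0\|_{s'}\le\eps^{N'}$, equation \eqref{Z} has a solution $Z\in C^2([0,\tau_0/\eps^2],\cX^s)$ with
\[
Z(0)=\Zapp(0)+R^0,\qquad|Z-\Zapp|_s\le\eps^N .
\]
\end{theorem}

The main step is the following linear estimate.

\begin{lemma}\label{tame}
For every $s\ge4$ there is an exponent $L_s$, depending only on $s$, such that the following holds. Let $\Zapp$ be of the form \eqref{Zapp}, and let $Z,f\in C^\infty([0,\tau_0/\eps^2],\cX^\infty)$ with $|Z-\Zapp|_d\le\eps^3$. Then $D\Phi(Z)R=f$, $R(0)=0$, has a solution in the same space, independent of $s$, and
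\[
|R|_s\lesssim\eps^{-L_s}\big([f]_{s+d}+|Z|_{s+d}[f]_d\big).
\]
\end{lemma}

Until this lemma is proved, $Z$ is as in its statement, and all constants are uniform in $Z$. Let
\[
n=\langle X\rangle^{-1},\qquad m=n+\eps^{1/2},\qquad A_+=A,\qquad A_-=\bar A .
\]
We expand $\tilde u$ and $v$ at $\Zapp$ in the same way as $F$, and we apply Sobolev's embedding to the Taylor remainders and to $Z-\Zapp$. This gives
\begin{equation}\label{coef}
(\tilde u,\,\cA-1,\,a-1)=\eps\sum_\pm A_\pm\EE^{\pm1}\mathbf a_\pm(y)+\eps^2m\,\mathbf a' ,
\end{equation}
where the $\mathbf a_\pm$ are fixed smooth functions and $\partial_t^i\nabla^j\mathbf a'=\OO(1)$ for $i\le1$, $j\le3$. In particular the left-hand side and these derivatives of it are $\OO(\eps m^2)$.

A \emph{weight} is a function $w(X)>0$ such that, uniformly in $\eps$,
\[
|\partial_X^jw|\lesssim w\quad(j\le3),\qquad w(X)\lesssim\langle X-X'\rangle^Cw(X').
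\]
Examples are $n$, $m$, and products and inverses of weights. We call an operator $T$ \emph{almost local} if $\|T\|\lesssim1$ and $\|wTw^{-1}-T\|\le C_w\eps$ for every weight $w$. This property is preserved under composition, under conjugation by weights and under taking uniformly bounded inverses.

Multiplication by functions bounded in $W^{1,\infty}$ is almost local. So are $\cK$, $\nabla:\cV\to L^2$ and $\Div:L^2\to\cV^*$, and hence $G$, $Q$ and $\cP$. Fourier multipliers with smooth compactly supported symbols, acting between the spaces $\cH$ and $L^2(\R)$, are almost local as well. This follows from the rapid decay of their kernels and from $L^2(\R,\fh)\subset\cH\subset H^{-1}(\R,\fh)$. For these multipliers and for $T=G^0(D)$ we also have
\begin{equation}\label{commA}
\|m^{-1}[T,A_\pm]\|\lesssim\eps ,
\end{equation}
because the $X$-derivatives of $A$ are $\OO(n)$.

We insert \eqref{coef} into $G=G^0+G\Div(\cA-1)\nabla G^0$ and $[\partial_x,G]=G\Div\cA_x\nabla G$. With almost local $T$ and $T'$ we obtain
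\begin{equation}\label{P1}
\cP-\cC(D)=\eps\,mTm,\qquad \cP_x:=[\partial_x,\cP]=\eps\,mT'm .
\end{equation}
Now we iterate the identity for $G$ once and move $A_\pm\EE^{\pm1}$ to the left by \eqref{commA}. This gives smooth symbols $P_\pm(k)$ on $\fh$ such that
\begin{equation}\label{P2}
\Big\|m^{-1}\partial_x\Big(\cP-\cC(D)-\eps\sum_\pm A_\pm\EE^{\pm1}P_\pm(D)\Big)M(D)\Big\|\lesssim\eps^2
\end{equation}
for every smooth compactly supported symbol $M$. Here $\partial_x$ is harmless, since it falls either on a coefficient or on $M(D)$.

\subsection{The construction of the energy}

For $|k|\le k_2$ let $e(k)$ be a smooth normalized eigenvector of $\cC(k)$ for $c(k)$, and let $\pi(k)r=(r,e(k))_k$. We fix smooth cutoffs $\chi_0$ and $\chi$, supported in $(-k_2,k_2)$, with $\chi_0=1$ on $[-k_1,k_1]$ and $\chi=1$ on $\operatorname{supp}\chi_0$. Whenever a symbol defined on $[-k_2,k_2]$ is used as a multiplier, it is cut off smoothly outside a neighborhood of $\operatorname{supp}\chi$. We often omit the argument $D$.

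The first lemma says that the packet overtakes all waves which are not seen by $\chi_0\pi$.

\begin{lemma}\label{mourre}
There are $\delta,C_1>0$ and a smooth compactly supported symbol $B(k)$ on $\fh$ such that for all $k\in\R$ and $r\in\fh$
\[
\sigma\Re\big((c_g-\Gamma(k)-ik[\cC(k),B(k)])r,r\big)_k\ \ge\ \delta|r|_k^2-C_1|\chi_0(k)\pi(k)r|^2 .
\]
\end{lemma}

{\bf Proof.}
For large $|k|$ the inequality holds with $B=0$, by Lemma \ref{spec} c). If it holds at some $k$, then it holds nearby with the same $B$ and with $\delta/2$. It is also preserved under convex combinations of the $B$. By compactness and a partition of unity it therefore suffices to treat one fixed $k$.

Let $k\ne0$ and
\[
B_S=-\frac{2}{kS}\int_0^S\!\!\int_0^{\theta}e^{i\theta'\cC}\cC Ke^{-i\theta'\cC}\,d\theta'\,d\theta .
\]
By \eqref{Gamma},
\[
\Gamma+ik[\cC,B_S]=\cC(1-2K_S),\qquad K_S=\frac1S\int_0^Se^{i\theta\cC}Ke^{-i\theta\cC}d\theta .
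\]
Let $E_\lambda$ be the eigenprojections of $\cC$. Since $K$ is compact, $K_S\to\sum_\lambda E_\lambda KE_\lambda$ in norm as $S\to\infty$. (Apply the mean ergodic theorem in the Hilbert--Schmidt class and use density.) Thus $\Gamma+ik[\cC,B_S]$ converges in norm to a self-adjoint operator $\Gamma_\infty$. It equals $\cC$ on the continuous subspace and $\lambda E_\lambda(1-2K)E_\lambda$ on each eigenspace. For $k=0$ we have $K=0$ and $\Gamma=\Gamma_\infty$.

Consider the orthogonal complement of the eigenvector for $c(k)$, or all of $\fh$ if the branch does not exist at $k$. If $\sigma=1$, then $\Gamma_\infty\le0<c_g$ there, by Lemma \ref{spec} b). If $\sigma=-1$, then $\Gamma_\infty\ge U(-1)>c_g$ there, because $K\ge0$ and $(kc_+)'>0$. On the eigenvector itself $\Gamma_\infty=\omega'(k)$. By \eqref{k12}, either $\sigma(c_g-\omega'(k))>0$ or $\chi_0(k)=1$. So the inequality holds for large $S$ and $C_1$.
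\qed
\medskip

Next we correct the waves on the carrier branch for the presence of the packet. Since $\sigma\omega'(0)>\sigma c_g$, we can fix $0<k_3<\frac13\min(k_0,k_1-k_0)$ with
\begin{equation}\label{fast}
\sigma(\omega'(k)-c_g)>0\qquad\text{for }|k|\le3k_3 .
\end{equation}

\begin{lemma}\label{dress}
There are smooth symbols $e^\pm(k)\in\fh$ and $j_\pm(k)\in\C$, with $j_\pm$ supported in $[-k_3,k_3]$, such that
\[
\cT=e(D)+\eps\sum_\pm A_\pm\EE^{\pm1}e^\pm(D),\qquad J=\sum_\pm A_\pm\EE^{\pm1}j_\pm(D)
\]
have the following property. For all $b\in C^1([0,\tau_0/\eps^2],L^2(\R))$ with Fourier support in $\operatorname{supp}\chi$,
\[
\cL\cT b=\cT\big(b_t+i\omega(D)b\big)+\eps\,e\chi Jb+\eps^2m\mathcal Sb,\qquad\|\mathcal S\|_{L^2\to\cH}\lesssim1 .
\]
\end{lemma}

{\bf Proof.}
For $|k|\le k_2$ let
\[
\lambda_\pm(k)=\frac{\omega(k)\pm\omega_0}{k\pm k_0}.
\]
This is the mean value of $\omega'$ between $\mp k_0$ and $k$. So it is smooth and lies outside $I$, on the same side as $c$. It belongs to the spectrum of $\cC(k\pm k_0)$ only if it equals $c(k\pm k_0)$.

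This happens only for $k=0$. For $k=\mp k_0$ it would mean that $c_g=c(0)$. For any other $k\neq0$, the oddness of $\omega$ would give $\kappa,\kappa'>0$ with $\omega(\kappa+\kappa')=\omega(\kappa)+\omega(\kappa')$, which is impossible because $|c|$ is strictly decreasing.

Let $\tilde\jmath_\pm(k)$ be $\pi(k\pm k_0)P_\pm(k)e(k)$, multiplied by a cutoff which is supported in $[-k_3,k_3]$ and equals $1$ near $0$. Then
\[
\big(\cC(k\pm k_0)-\lambda_\pm(k)\big)e^\pm(k)+P_\pm(k)e(k)=\tilde\jmath_\pm(k)\,e(k\pm k_0)
\]
has a smooth solution $e^\pm$, which near $k=0$ is given by the reduced resolvent. Put $j_\pm=i(k\pm k_0)\tilde\jmath_\pm$. Up to terms of the form $\eps^2m\mathcal Sb$, we obtain from \eqref{commA}--\eqref{P2}
\[
\cL\cT b-\cT(b_t+i\omega b)=\eps\sum_\pm A_\pm\EE^{\pm1}e(D\pm k_0)j_\pm(D)b .
\]
Since $\chi=1$ on $\pm k_0+\operatorname{supp}j_\pm$, the right-hand side equals $\eps\,e\chi Jb$ up to such terms, again by \eqref{commA}.
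\qed
\medskip

Let $r$ solve $\cL r=\mathfrak f$, $r(0)=0$, and let it be smooth in $t$ and $x$ with all these derivatives in $\cH$. We write
\[
r=\cT b+r^\flat,\qquad g=b_t+i\omega(D)b .
\]
By Lemma \ref{dress},
\begin{gather*}
r^\flat_t+\partial_x\cC(D)r^\flat=H-e\,(g+\eps\chi Jb),\\
H:=\mathfrak f-\partial_x(\cP-\cC)r^\flat-(\cT-e)g-\eps^2m\mathcal Sb .
\end{gather*}
We define $b$ by
\begin{equation}\label{bdef}
g+\eps\chi Jb=\chi\pi H,\qquad b(0)=0 .
\end{equation}
Since $\cT-e=\OO(\eps)$, this can be solved for $g$, and $\|g\|\lesssim\eps\|b\|+\eps\|r^\flat\|+\|\mathfrak f\|$. With $r^\flat=r-\cT b$ it becomes a linear differential equation with bounded coefficients for $b\in L^2(\R)$, and it preserves the Fourier support in $\operatorname{supp}\chi$. The function $\chi_0\pi r^\flat$ is annihilated by $\partial_t+i\omega(D)$ and vanishes at $t=0$. Hence
\begin{equation}\label{orth}
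\chi_0\pi r^\flat=0 .
\end{equation}

Let $b_0=\chi_3(D)b$ be the long wave part of $b$, where the smooth cutoff $\chi_3$ equals $1$ on $[-k_3,k_3]$ and is supported in $[-2k_3,2k_3]$. We have $Jb=Jb_0$, and $\chi_3(k\pm k_0)j_\pm(k)=0$. Thus
\[
\|Jb\|\lesssim\|mb_0\|,\qquad\|m^{-1}\chi_3Jb\|\lesssim\eps\|b\| .
\]
Using \eqref{P1}, $\|m^{-1}(\cT-e)\|\lesssim\eps$ and $\|m^{-1}\mathfrak f\|\lesssim\eps^{-1/2}\|\mathfrak f\|$, we arrive at the system
\begin{align}
\cL r^\flat&=\eps\,mT_1mr^\flat+\varrho_1,\label{s1}\\
(\partial_t+i\omega(D))b_0&=\eps\,mT_2mr^\flat+\varrho_2,\label{s2}\\
(\partial_t+i\omega(D))b&=\eps\,mT_3mr^\flat-\eps\chi Jb_0+\varrho_3.\label{s3}
\end{align}
Here the $T_i$ are almost local, and
\begin{equation}\label{Theta}
\|m^{-1}\varrho_i\|\lesssim\Theta:=\eps^2\big(\|b\|+\|r^\flat\|\big)+\eps^{-1/2}\|\mathfrak f\| .
\end{equation}
At order $\eps$ the system is triangular. For a large constant $M$ we introduce the weights
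\[
w=\exp(\sigma M\arctan X),\qquad\tilde w=\exp(-\sigma\arctan X),
\]
which are bounded from above and below, and the energies
\begin{align}
\cE^\flat(r)&=\langle Qwr,wr\rangle+2\eps\sigma M\Re\big(B(D)nwr,nwr\big),\nonumber\\
\cE&=\cE^\flat(r^\flat)+\delta_2\|\tilde wb_0\|^2+\eps\|b\|^2 .\label{energy}
\end{align}
The small constant $\delta_2>0$ will be chosen below.

\subsection{Fundamental properties of the energy}

For fixed $M$ and small $\eps$, $\cE^\flat(r)$ is equivalent to $\|r\|^2$. Its main property is that it absorbs any localized term of order $\eps$.

\begin{lemma}\label{weighted}
Let $T$ be almost local on $\cH$. If $M$ is large enough, then there are $\delta_1,C>0$ such that every solution of $\cL r=\eps\,mTmr+\varrho$ with $r,r_x,r_t\in C^0([0,\tau_0/\eps^2],\cH)$ satisfies
\[
\frac{d}{dt}\cE^\flat(r)\le-\delta_1\eps\|mr\|^2+C\big(\eps^2\|r\|^2+\eps\|\chi_0\pi r\|^2+\eps^{-1}\|m^{-1}\varrho\|^2\big).
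\]
\end{lemma}

{\bf Proof.}
We denote by $C_0$ constants which do not depend on $M$. All other constants may depend on $M$.

\emph{Step 1: the unweighted energy.} Let $r=(\mu,\zeta,\xi_0)$ be arbitrary and $\psi=G\mu$. Since $\cK$ is symmetric, $\Re\langle Qr,\partial_x\cK Qr\rangle=0$. Moreover
\begin{align*}
-2\Re\langle\psi,\partial_x(\tilde u\mu)\rangle&=2\Re\int_\Sigma\cA\nabla\psi\cdot\nabla(\tilde u\bar\psi_x)\\
&=\int_\Sigma\Big(2\Re\big((\cA\nabla\psi\cdot\nabla\tilde u)\bar\psi_x\big)-(\tilde u\cA)_x\nabla\psi\cdot\nabla\bar\psi\Big).
\end{align*}
The other terms of $\frac{d}{dt}\langle Qr,r\rangle-2\Re\langle Qr,\cL r\rangle$ are
\[
-\int_\Sigma\big(\cA_t\nabla\psi\cdot\nabla\bar\psi+\tilde u_x|\zeta|^2\big)+\int_\R(a_t+\tilde ua_x-\tilde u_xa)|\xi_0|^2 .
\]
All coefficients are $\OO(\eps m^2)$, and $\nabla G$ is almost local. Hence
\begin{equation}\label{basic}
\frac{d}{dt}\langle Qr,r\rangle\le2\Re\langle Qr,\cL r\rangle+C_0\eps\|mr\|^2 .
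\end{equation}

\emph{Step 2: the commutator with the weight.} Let $\vartheta=w_x/w=\eps\sigma Mn^2$. Then
\[
[\cL,w]w^{-1}=-c_g\vartheta+\vartheta\,w\cP w^{-1}+\cK\partial_x(Q-wQw^{-1}).
\]
Only $G$ contributes to the last term, and $G-wGw^{-1}=G\,(w\cD w^{-1}-\cD)\,wGw^{-1}$. With $\mathbf e_1=(1,0)$ we have
\[
(w\cD w^{-1}-\cD)\psi=2\vartheta\psi_x+\Big[\vartheta((\cA-1)\nabla\psi)_1+\Div\big(\vartheta\psi(\cA-1)\mathbf e_1\big)+(\vartheta_x-\vartheta^2\cA_{11})\psi\Big].
\]
The bracket and its $x$-derivative are both $\OO(\eps^2\|\psi\|_\cV)$ in $\cV^*$. Since $[\partial_x,G]$, $G-G^0$ and $wGw^{-1}-G$ are $\OO(\eps)$, it follows that
\[
\partial_x(G-wGw^{-1})=2G^0\partial_x\vartheta\partial_xG^0+\OO(\eps^2)=-2\eps\sigma M\,nD^2G^0(D)^2n+\OO(\eps^2)
\]
as operators from $\cV^*$ to $\cV$. By \eqref{Gamma} and \eqref{P1} we obtain, in the operator norm of $\cH$,
\begin{equation}\label{comm}
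[\cL,w]w^{-1}=\eps\sigma M\,n\big(\Gamma(D)-c_g\big)n+\OO(\eps^2).
\end{equation}

\emph{Step 3: conclusion.} Let $\hat r=nwr$. After multiplication by any smooth compactly supported function of $D$, the expression $\hat r_t+\partial_x\cC(D)\hat r$ is $\OO(\eps\|r\|+\|\varrho\|)$. Since $B$ has compact support and $\cC$ is self-adjoint,
\[
\frac{d}{dt}\Re(B\hat r,\hat r)=\Re\big(iD[\cC,B]\hat r,\hat r\big)+\OO\big(\eps\|r\|^2+\|r\|\|\varrho\|\big).
\]
We apply \eqref{basic} to $wr$ and use \eqref{comm}, $wTw^{-1}=T+\OO(\eps)$ and Lemma \ref{mourre}. This gives
\[
\frac{d}{dt}\cE^\flat(r)\le-2\eps M\delta\|\hat r\|^2+2\eps MC_1\|\chi_0\pi\hat r\|^2+C_0\eps\|mwr\|^2+C\eps^2\|r\|^2+C\|mr\|\|m^{-1}\varrho\| .
\]
We have $\|\chi_0\pi\hat r\|\lesssim\|\chi_0\pi r\|+\eps\|r\|$ and $\|mwr\|^2\le2\|\hat r\|^2+2\eps\|wr\|^2$. If $M\delta\ge C_0+1$, the first and third terms together are at most $-\eps\|mwr\|^2+C\eps^2\|r\|^2$. Young's inequality for the last term completes the proof.
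\qed

\subsection{The energy estimates}

\begin{lemma}\label{L2}
Let $r$ solve $\cL r=\mathfrak f$, $r(0)=0$, and let all its derivatives in $t$ and $x$ be continuous with values in $\cH$. Then
\[
\sup_{0\le t\le\tau_0/\eps^2}\|r\|\lesssim\eps^{-5/2}\sup_{0\le t\le\tau_0/\eps^2}\|\mathfrak f\| .
\]
\end{lemma}

{\bf Proof.}
By Lemma \ref{weighted}, \eqref{orth} and \eqref{s1},
\[
\frac{d}{dt}\cE^\flat(r^\flat)\le-\delta_1\eps\|mr^\flat\|^2+C\eps^2\|r^\flat\|^2+C\eps^{-1}\Theta^2 .
\]
The long waves overtake the packet, which is why $\tilde w$ has the opposite monotonicity. Taylor's formula gives
\[
[\partial_t+i\omega(D),\tilde w]\tilde w^{-1}=-\eps\sigma\,n(\omega'(D)-c_g)n+\OO(\eps^2).
\]
Up to an error $\OO(\eps\|b_0\|)$, the function $n\tilde wb_0$ has its Fourier support in $|k|\le3k_3$. So \eqref{fast} and \eqref{s2} give, for some $\delta_3>0$,
\[
\frac{d}{dt}\|\tilde wb_0\|^2\le-\delta_3\eps\|mb_0\|^2+C\eps\|mr^\flat\|^2+C\eps^2\|b_0\|^2+C\eps^{-1}\Theta^2 .
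\]
Finally, by \eqref{s3},
\[
\frac{d}{dt}\,\eps\|b\|^2\le C\eps^2\|b\|\big(\|mr^\flat\|+\|mb_0\|\big)+C\eps\|b\|\Theta .
\]
We choose $\delta_2$ in \eqref{energy} so small that $C\delta_2\le\delta_1/2$. By Young's inequality, the first term in the last estimate is absorbed by the two negative terms at the cost of $C\eps^3\|b\|^2$. By \eqref{Theta}, $\eps^{-1}\Theta^2\lesssim\eps^2\cE+\eps^{-2}\|\mathfrak f\|^2$. Hence
\[
\frac{d}{dt}\cE\lesssim\eps^2\cE+\eps^{-2}\|\mathfrak f\|^2 .
\]
Gronwall's inequality and $\|r\|^2\lesssim\eps^{-1}\cE$ give the claim.
\qed
\medskip

{\bf Proof of Lemma \ref{tame}.}
\emph{Step 1: existence.} Fix $\eps$ and put $\mathfrak f=\cJ f$. For $\beta>0$ the equation $\cL r=\beta r_{xx}+\mathfrak f$, $r(0)=0$, can be solved with the heat semigroup in $x$. We have $\Re\langle Qr,r_{xx}\rangle\lesssim\|r\|^2$. Therefore \eqref{basic}, applied to the $x$-derivatives of the equation, bounds all $\partial_x^jr$ in $\cH$ uniformly in $\beta\le1$. As $\beta\to0$ we obtain a solution $r=(\mu,\zeta,\xi_0)$ of $\cL r=\mathfrak f$ with the regularity required in Lemma \ref{L2}.

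Let $\psi=G\mu$, and define $\xi$ and $p$ by the transport equations \eqref{xi} and \eqref{p} with zero data. By uniqueness for these equations, $\xi|_{y=-1}=0$, $\xi|_{y=0}=\xi_0$ and $\varkappa\xi=\zeta$. The difference $\mu-U''\xi-p\delta_0$ is annihilated by $\partial_t+\partial_x\tilde u$. So it vanishes, by the computation which led to \eqref{basic}. Using \eqref{xi} and $-\Div(\cA\nabla\psi)=U''\xi$ alternately shows that $\xi,\psi\in H^\infty(\Sigma)$. With $\rho$ from \eqref{rho}, the pair $R=(\xi,\rho)$ solves $D\Phi(Z)R=f$, by Lemma \ref{lin}.

\emph{Step 2: horizontal derivatives.} Put
\[
\mathcal N_j=[f]_{j+8}+(1+|Z|_{j+8})[f]_8 .
\]
Since $|Z|_8\lesssim1$, interpolation gives
\begin{equation}\label{interp}
(1+|Z|_{i+8})\,\mathcal N_j\lesssim\mathcal N_{i+j}.
\end{equation}
We write $g\preceq\mathcal N_j$ if $\sup_tg\lesssim\eps^{-L}\mathcal N_j$ with an $L$ which depends only on $j$.

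Let $\cP^{(i)}$ and $G^{(i)}$ be the $i$-fold commutators with $\partial_x$. The norms of $\cP^{(i+1)}$ and $G^{(i+1)}$, and the $W^{i+2,\infty}$-norms of $u$, $v$, $\cA$ and $a$, are $\OO(1+|Z|_{i+8})$. This follows from \eqref{tameF}, Sobolev's embedding and interpolation. For $j\ge1$,
\[
\cL\,\partial_x^jr=-j\cP_x\partial_x^jr+\partial_x^j\mathfrak f-\sum_{i=1}^{j}\binom{j+1}{i+1}\cP^{(i+1)}\partial_x^{j-i}r .
\]
By \eqref{P1}, Lemma \ref{weighted} applies to $\partial_x^jr$, with an $M$ that depends on $j$. Also $\|\chi_0\pi\partial_x^jr\|\lesssim\|r\|$. Starting from Lemma \ref{L2}, induction on $j$ with Gronwall's inequality and \eqref{interp} gives
\begin{equation}\label{hor}
\|\partial_x^jr\|+\|\partial_x^j\psi\|_{H^1(\Sigma)}\preceq\mathcal N_j .
\end{equation}

\emph{Step 3: vertical derivatives.} Let $g_t+(ug)_x+lu_xg=\varrho$ in $\Sigma$, with a constant $l$ and $g(0)=0$. Then
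\[
\frac{d}{dt}\int_\Sigma w^2g^2=\int_\Sigma\big(2\eps\sigma Mn^2(u-c_g)-(2l+1)u_x\big)w^2g^2+2\int_\Sigma w^2g\varrho .
\]
Here $\sigma(c_g-u)$ has a positive lower bound and $|u_x|\lesssim\eps n^2+\eps^2$. For large $M$ we conclude that
\begin{equation}\label{transp}
\sup_t\|g\|_{L^2}\lesssim\eps^{-2}\sup_t\|\varrho\|_{L^2}.
\end{equation}

We now show by induction on $s$ that
\begin{equation}\label{vert}
\|\psi\|_{H^{s+1}(\Sigma)}+\|\xi\|_{H^s(\Sigma)}\preceq\mathcal N_s .
\end{equation}
For $s=0$ this follows from \eqref{hor}, \eqref{xi} and \eqref{transp}. Let $s\ge1$. The derivatives of $\psi$ of order $s+1$ with at most one $\partial_y$ are bounded by \eqref{hor}. For the others we solve $-\Div(\cA\nabla\psi)=U''\xi$ for $\psi_{yy}$ and differentiate $s-1$ times. Induction on the number of $y$-derivatives and \eqref{interp} then give the bound for $\psi$, since only $\|\xi\|_{H^{s-1}}$ enters.

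For $l+j=s$, the function $g=\partial_x^l\partial_y^j\xi$ satisfies the transport equation above with
\[
\varrho=\partial_x^l\partial_y^j(f_1-\psi_x)-ju_y\,\partial_x^{l+1}\partial_y^{j-1}\xi+\dots
\]
The dots stand for products of a derivative of $u$ of order $i+1$ with a derivative of $\xi$ of order $s-i$, where $1\le i\le s$. So \eqref{transp}, \eqref{interp} and induction on $j$ prove \eqref{vert}.

By \eqref{rho} and \eqref{vert}, $\|R\|_s\preceq\mathcal N_s$. The equation $R_t=f-\partial_xDF(Z)R$ and \eqref{tameF} then give $|R|_s\preceq\mathcal N_{s+2}$, which is the assertion.
\qed
\medskip

{\bf Proof of Theorem \ref{thm2}.}
We use smoothing operators $S_\theta$ on $\cX^4$, $\theta\ge1$, which satisfy for $4\le i\le j$
\[
\|S_\theta R\|_j\lesssim\theta^{j-i}\|R\|_i,\qquad\|R-S_\theta R\|_i\lesssim\theta^{i-j}\|R\|_j .
\]
To construct them, extend $\xi$ to $\R^2$ and truncate the Fourier transforms of $\xi$ and $\rho$ at frequency $\theta$. Then subtract the trace at $y=-1$, multiplied by a cutoff in $\theta(y+1)$.

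We may assume that $s\ge3d$ and $N\ge3$. Put
\[
\alpha=\max(8d+2,\,s+2),\qquad s_1=2\alpha+7d+3,\qquad s'=s_1+2d .
\]
Let $L\geq1$ be an integer with $L\ge L_d,L_{s_1}$, and let
\[
\theta_0=\eps^{-3L-N},\qquad\theta_{j+1}=\theta_j^{3/2},\qquad N'=\alpha(3L+N)+1 .
\]
By Lemma \ref{app} we can choose $\Zapp$ with $[\Phi(\Zapp)]_{2d}\lesssim\eps^{N'}$. We define $Z_0=\Zapp+R^0$ and
\[
Z_{j+1}=Z_j+S_{\theta_j}R_j,\qquad D\Phi(Z_j)R_j=-\Phi(Z_j),\qquad R_j(0)=0 .
\]
We claim that, for small $\eps$ and all $j$,
\begin{equation}\label{ind}
[\Phi(Z_j)]_{2d}\le\theta_j^{-\alpha},\qquad|Z_j|_{s'}\le\theta_j^{4d+2},\qquad|Z_{i+1}-Z_i|_s\le\theta_i^{-1}\quad(i<j).
\end{equation}
This holds for $j=0$. Suppose that it holds for $j$, and write $\theta=\theta_j$. Then $|Z_j-\Zapp|_s\le\eps^N$. So Lemma \ref{tame} applies, and together with \eqref{tameF} it gives
\[
|R_j|_d\lesssim\eps^{-L}\theta^{-\alpha},\qquad|R_j|_{s_1}\lesssim\eps^{-L}\theta^{4d+2}.
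\]
Hence
\[
|S_\theta R_j|_s\lesssim\eps^{-L}\theta^{s-d-\alpha},\qquad|S_\theta R_j|_{s'}\lesssim\eps^{-L}\theta^{6d+2}.
\]
Both $Z_j$ and $Z_{j+1}$ are small in $|\cdot|_{3d}$, so Taylor's formula yields
\[
[\Phi(Z_{j+1})]_{2d}\lesssim|S_\theta R_j|_{3d}^2+|R_j-S_\theta R_j|_{3d}
\lesssim\eps^{-2L}\theta^{4d-2\alpha}+\eps^{-L}\theta^{7d+2-s_1}\lesssim\eps^{-2L}\theta^{-1}\theta_{j+1}^{-\alpha}.
\]
The constants do not depend on $j$, and $\eps^{-2L}\theta^{-1}\le\eps$. This proves \eqref{ind} for $j+1$.

Thus $Z_j$ converges in $|\cdot|_s$ to a solution $Z$ of \eqref{Z} with $|Z-\Zapp|_s\le\eps^N$. All $Z_j$ have the prescribed initial value, and so does $Z$.
\qed
\medskip

{\bf Proofs of Theorem \ref{main} and Corollary \ref{cor}.}
We apply Theorem \ref{thm2} with $R^0=0$, $N=3$ and $s+6$ in place of $s$. By Section \ref{sec2}, $Z$ defines a classical solution of \eqref{euler}--\eqref{bot} which tends to the current as $|x|\to\infty$. To first order, $(\eta,u,v)$ equals $(h,q,-\phi_x)$ at $y=0$. For $\EE\pp_1$ this is $\EE\,(1,c_0^{-1},-i\omega_0)$. By \eqref{Zapp}, $\mathrm{Err}$ is therefore $\eps^2$ times a packet, up to a term which is $\OO(\eps^3)$ in $H^{s+1}(\R)$. This proves Theorem \ref{main}.

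The flow of \eqref{NLS} is global, continuous in $H^1(\R)$, and preserves $\mathcal S(\R)$. So an $H^1$-solution $A$ is the uniform limit on $\R\times[0,\tau_0]$ of Schwartz solutions $A_j$. We apply Theorem \ref{main} to $A_j$ and let $j=j(\eps)$ tend to infinity sufficiently slowly. This proves Corollary \ref{cor}.
\qed

\end{document}
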